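\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{con}{Conventions}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\HH}{\mathrm{H}}

\title{Good reduction and fibrations over the projective line}
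\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Shafarevich finiteness passes from fibres to total spaces, for fibrations over the projective line with two marked smooth fibres. The fibres may be Calabi--Yau, or canonically polarised with a Torelli property, and they may have any dimension. In particular, we obtain the Shafarevich conjecture for such fibrations in non-hyperelliptic curves, K3 surfaces and abelian varieties. These results rest on a finiteness theorem for the singular points of the monodromy, which holds for arbitrary fibres. We prove it by combining the Mellin transform with Diophantine approximation on \'etale covers of parameter spaces.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be a number field and $S$ a finite set of places of $K$. By Faltings \cite{Fal}, only finitely many curves over $K$ of a given genus $g\geq 2$ have good reduction outside $S$. The corresponding statement, known as the Shafarevich conjecture, is expected for canonically polarised varieties and polarised Calabi--Yau varieties of every dimension.

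Most known cases come from one of two sources. Either one attaches a curve or an abelian variety to the variety and appeals to Faltings \cite{And,JL,JLM}, or the variety maps to a commutative algebraic group and one uses the method of Lawrence and Venkatesh \cite{LV}. The second approach is due to Lawrence--Sawin \cite{LS} and Kr\"amer--Maculan \cite{KM} for abelian varieties. Ji \cite{Ji} adapted it to hypersurfaces in tori, under hypotheses on monodromy and Hodge numbers.

Javanpeykar, Loughran and Mathur \cite{JLM} showed that, for hypersurfaces, the conjecture in one dimension implies it in all lower dimensions. Our purpose is to move upwards in dimension, from a variety to the fibrations which contain it as a fibre.

\begin{definition}\label{def:marked}
Fix an integer $N$ and a polynomial $h$. A \emph{marked fibration of type $(N,h)$} over a scheme $B$ is a closed subscheme $Y\subset \PP^N\times\PP^1\times B$ with the following properties.
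\begin{enumerate}
\item $Y$ is smooth over $B$, and its geometric fibres are connected with Hilbert polynomial $h$ for $\OO(1,1)$.
\item The projection $f\colon Y\to\PP^1_B$ is surjective, and is smooth along $Y_0=f^{-1}(0)$ and $Y_\infty=f^{-1}(\infty)$.
\end{enumerate}
We write $c$ for the coordinate on $\PP^1$. \emph{Scaling} means replacing $c$ by $\lambda c$.
\end{definition}

So a marked fibration over $\OO_{K,S}$ is one for which the pair $(Y,Y_0+Y_\infty)$ has good reduction outside $S$. Nothing is required of the singular fibres, and this is the source of the difficulty. If the critical values of $f$ stayed distinct modulo all primes outside $S$, the unit equation would leave finitely many possibilities for them up to scaling, as in \cite{BM}. But critical values can collide while the total space remains smooth. We show that they are severely constrained all the same.

\subsection{Canonically polarised fibres}
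We say that a smooth projective variety $X$ of dimension $m$ has the \emph{Torelli property} if $\Aut(X)$ acts faithfully on $\HH^m(X,\CC)$ and the map
\[
\HH^1(X,T_X)\longrightarrow\bigoplus_{p+q=m}\Hom\big(\HH^{p,q}(X),\HH^{p-1,q+1}(X)\big)
\]
is injective.

\begin{theorem}\label{thm:can}
Let $X$ be a smooth projective variety over $\Qbar$ with ample canonical bundle and the Torelli property. Consider the marked fibrations of type $(N,h)$ over $\OO_{K,S}$ such that $\omega_{Y/\PP^1}$ is $f$-ample, $f_{\Qbar}$ is not isotrivial, and $Y_{0,\Qbar}\cong X$. Up to scaling, they fall into finitely many isomorphism classes over $\PP^1_{\Qbar}$.
\end{theorem}

The variety $X$ may be simply connected and may have any Hodge level. There is no hypothesis on the monodromy, and $Y_\infty$ is not fixed. When the Shafarevich conjecture is known for the fibres, $Y_0$ need not be fixed either.

\begin{corollary}\label{cor:surf}
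Consider the marked fibrations of type $(N,h)$ over $\OO_{K,S}$ in curves of genus $g\geq2$, with $\omega_{Y/\PP^1}$ $f$-ample and $f_{\Qbar}$ not isotrivial. If $g\geq3$, require that $Y_{0,\Qbar}$ or $Y_{\infty,\Qbar}$ is not hyperelliptic. Up to scaling, they fall into finitely many isomorphism classes over $\PP^1_{\Qbar}$.
\end{corollary}

\subsection{Calabi--Yau fibres}
When the fibres have trivial canonical bundle there is no preferred birational model of $Y$. We therefore state our result for the geometric generic fibre of $f$, which is a variety over a fixed algebraic closure of $\Qbar(c)$.

\begin{theorem}\label{thm:CY}
Consider the marked fibrations of type $(N,h)$ over $\OO_{K,S}$ for which $Y_{0,\Qbar}$ is connected with trivial canonical bundle. Each of the following classes gives rise to only finitely many geometric generic fibres, up to isomorphism and scaling.
\begin{enumerate}
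\item Those for which $(Y_0,\OO(1))_{\Qbar}$ is isomorphic to a given polarised variety.
\item Those with fibres of dimension at least $2$ for which some fibre of $f_{\Qbar}$ has an ordinary double point as its only singularity.
\end{enumerate}
\end{theorem}

Part (2) applies even to fibres for which the Shafarevich conjecture is open. The double point need not remain one modulo primes.

\begin{corollary}\label{cor:K3}
The marked fibrations of type $(N,h)$ over $\OO_{K,S}$ for which $Y_{0,\Qbar}$ is a K3 surface or an abelian variety have only finitely many geometric generic fibres, up to isomorphism and scaling.
\end{corollary}

\subsection{Singular sets}
Both theorems are deduced from a statement about arbitrary fibres. For a local system $\LL$ on a dense open subset of $\PP^1_\CC$, let $\Sigma(\LL)$ be the set of points around which $\LL$ has non-trivial monodromy.

\begin{theorem}\label{thm:sing}
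Let $f$ range over all marked fibrations of type $(N,h)$ over $\OO_{K,S}$. Let $\LL$ range over the irreducible summands of the local systems $R^if_*\CC$ on the set of regular values of $f_\CC$. Then the sets $\Sigma(\LL)\subset\Qbar^\times$ fall into finitely many orbits under scaling.
\end{theorem}

For example, suppose that $f_\CC$ comes from a Lefschetz pencil with non-zero vanishing cohomology. Then the theorem applies to the whole set of critical values.

Here is the idea of the proof. Over a parameter space $Z$, we twist $\LL$ by a character $\chi$ of $\pi_1(\Gm)$ and take cohomology on $\Gm$. This gives a local system on all of $Z$, even where critical values collide. At a boundary divisor where two points of $\Sigma(\LL)$ acquire different orders of magnitude, the local monodromy has eigenvalues involving different powers of $\chi$. The Mellin transform of a simple $\mathcal D$-module is simple, so the resulting eigenspace decomposition has infinite orbit under $\pi_1(Z)$. Hence the boundary divisor breaks into arbitrarily many pieces in finite \'etale covers, and the Subspace Theorem applies.

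Twisting by characters was brought into this subject by Lawrence and Sawin \cite{LS}, and used for tori in \cite{Ji}. The Mellin transform of $\mathcal D$-modules is that of Loeser and Sabbah \cite{LSab}. Creating boundary components by an \'etale cover before applying the Subspace Theorem is the strategy of Corvaja and Zannier's proof of Siegel's theorem \cite{CZ}. We use the Subspace Theorem in the form given by Ru and Vojta \cite{RV}.

\begin{remark}
We do not prove the Shafarevich conjecture for projective hypersurfaces \cite[Conj.~1.1]{JLM}, and our results are ineffective. The method needs both marked fibres. Indeed, Theorem \ref{thm:sing} fails if good reduction is imposed on only one of them: take $Y=\PP^1$ and $f=\frac{a_1}{x}+\frac{a_2}{x-1}+\frac{a_3}{x+1}$, where $2$ and the $a_i$ are $S$-units.
\end{remark}

\subsection*{Outline of the paper}
The Diophantine input is in \S\ref{sec:int} and the geometric input is in \S\ref{sec:mellin}. They are combined in \S\ref{sec:sing} to prove Theorem \ref{thm:sing}. We treat Calabi--Yau fibres in \S\ref{sec:CY} and canonically polarised fibres in \S\ref{sec:can}.

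\begin{con}
We fix embeddings $K\subset\Qbar\subset\CC$, and $S$ contains the archimedean places. Varieties are irreducible. Fundamental groups and local systems refer to the complex topology. We write $h_A$ for the height attached to a divisor $A$ and $m_S(\cdot,E)$ for the sum over $S$ of the local heights attached to $E$. Both are normalised to be invariant under field extension.
\end{con}

\section{Integral points and \'etale covers}\label{sec:int}

Let $Z$ be a separated scheme or algebraic space of finite type over $\Qbar$. A subset of $Z(\Qbar)$ is \emph{integral} if it consists of $\OO_{K',S'}$-points of a finite type model of $Z$, for some $K'$ and $S'$. Integrality is preserved by taking images and by intersecting with closed subspaces. By the Chevalley--Weil theorem, it is preserved by taking preimages under finite \'etale morphisms. A dense integral set also gives a dense integral set on any proper birational modification.

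We shall use the following two consequences of the Subspace Theorem.

\begin{theorem}[Laurent \cite{Lau}]\label{thm:laurent}
A closed subvariety of $\Gm^r$ with a dense integral subset is a translate of a subtorus.
\end{theorem}

\begin{theorem}[Ru--Vojta, {\cite[General Theorem]{RV}}]\label{thm:RV}
Let $B$ be a projective variety over $K$ and $A$ an ample divisor on $B$. Let $D_1,\dots,D_q$ be pairwise disjoint non-zero effective Cartier divisors, and put
\[
\beta=\min_i\ \liminf_{r\to\infty}\frac{\sum_{l\geq1}h^0(rA-lD_i)}{r\,h^0(rA)}.
\]
For every $\epsilon>0$ we have $m_S(y,\sum D_i)\leq(\beta^{-1}+\epsilon)h_A(y)+O(1)$ for all $y\in B(K)$ outside a proper closed subset.
\end{theorem}

\begin{lemma}\label{lem:split}
Let $B$ be a smooth projective variety over $K$ with an ample divisor $A$. Let $B^\circ\subset B$ be the complement of a simple normal crossings divisor, $E$ a geometrically irreducible component of this divisor, and $\Xi\subset B^\circ(K)$. Suppose that, for arbitrarily large $q$, there is a connected finite Galois \'etale cover of $B^\circ_{\Qbar}$ such that
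\begin{enumerate}
\item the points of $\Xi$ lift to it over a single number field, and
\item the normalisation $\pi\colon B'\to B_{\Qbar}$ in this cover has $q$ prime divisors over $E$.
\end{enumerate}
Then for every $\epsilon>0$ we have $m_S(y,E)\leq\epsilon h_A(y)+O(1)$ for all $y\in\Xi$ outside a proper closed subset.
\end{lemma}

\begin{proof}
Put $n=\dim B$. We may assume that $A+E$ is base point free. Locally analytically, each branch of $B'$ is dominated by a Kummer cover. So the prime divisors over $E$ are pairwise disjoint, and $\pi^*E=D_1+\dots+D_q$ with the $D_i$ Cartier, disjoint and conjugate. Set $A'=\pi^*A$. Then
\[
A'^{\,n}=(\deg\pi)A^n,\qquad A'^{\,n-1}\cdot D_i=(\deg\pi)(A^{n-1}\cdot E)/q .
\]
On $D_i$, the bundle $\OO(A'+D_i)$ agrees with $\pi^*\OO(A+E)$, so it is globally generated. Hence $\OO_{D_i}(-D_i)$ embeds in $\OO_{D_i}(A')$, and
\[
h^0(rA'-lD_i)-h^0(rA'-(l+1)D_i)\leq h^0\big(D_i,(r+l)A'\big).
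\]
Fix $\tau>0$. Summing these inequalities gives, for $0\leq l\leq\tau r$ and $r\to\infty$,
\[
\frac{h^0(rA'-lD_i)}{h^0(rA')}\geq1-\frac{n\tau(1+\tau)^{n-1}(A^{n-1}\cdot E)}{qA^n}-o(1).
\]
Thus $\beta\geq\tau/2$ once $q$ is large in terms of $\tau$. Now apply Theorem \ref{thm:RV} to the lifts of $\Xi$, over a number field over which everything is defined. The lemma follows, as $\tau$ is arbitrary.
\end{proof}

We now turn this into a statement about fundamental groups.

\begin{proposition}\label{prop:index}
Let $Z$ be a smooth variety over $\Qbar$ with a dense integral subset, and let $a\colon Z\to\mathbb A^e$ be a non-constant morphism. Then every dense open subset of $Z$ contains a dense affine open $Z^\circ$ for which there exist
\begin{itemize}
\item a smooth connected subvariety $F\subset Z^\circ$ on which $a$ is constant, and
\item a boundary divisor $D$ of a smooth compactification of $Z^\circ$ along which $a$ has a pole,
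\end{itemize}
with the following property. Let $z\in F(\CC)$, and let $\gamma\in\pi_1(Z^\circ,z)$ be a meridian of $D$. Let $\Pi$ be the subgroup generated by the image of $\pi_1(F,z)$ and the centraliser of $\gamma$. Then the images of $\Pi$ in the finite quotients of $\pi_1(Z,z)$ have bounded index.
\end{proposition}

\begin{proof}
Let $B$ be a smooth projective model of the algebraic closure of $\Qbar(a)$ in $\Qbar(Z)$. Shrinking $Z^\circ$ and blowing up $B$, we may arrange the following.
\begin{itemize}
\item The map $a$ induces a morphism $\bar a\colon B\to\PP^e$.
\item The map $\rho\colon Z^\circ\to B$ is smooth, and is a topological fibre bundle with connected fibres over its image $B^\circ$.
\item The complement of $B^\circ$ is a simple normal crossings divisor.
\end{itemize}
Let $F$ be a fibre of $\rho$. The pull-back of the hyperplane at infinity under $\bar a$ is a big divisor $P=\sum n_EE$ supported outside $B^\circ$. Choose a normal crossings compactification of $Z^\circ$ to which $\rho$ extends. For each component $E$ of $P$, choose a boundary divisor $D$ dominating $E$. We suppose that the index is unbounded for each of these $D$ and derive a contradiction.

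Let $\Xi\subset B^\circ$ be the image of the given integral points in $Z^\circ$. Enlarge $K$ so that all these data are defined over $K$. A finite quotient $G$ of $\pi_1(Z)$ gives a quotient $\bar G$ of $\pi_1(B^\circ)$, on dividing by the image of $\pi_1(F)$. By Chevalley--Weil for the $G$-cover of $Z$, the points of $\Xi$ lift to the $\bar G$-cover of $B^\circ$ over a single number field.

A decomposition group of $D$ in $\bar G$ is the image of the fundamental group of a punctured tubular neighbourhood of a dense open part of $D$. The meridian is central in this fundamental group. So the decomposition group of $D$ lies in the image of $\Pi$, and its index is unbounded as $G$ varies.

Next consider the completions $\mathcal K_E\subset\mathcal K_D$ of $\CC(B)\subset\CC(Z)$ at $E$ and $D$. The finite extensions of $\mathcal K_E$ inside $\mathcal K_D$ have bounded ramification index and bounded residue degree. So the absolute Galois group of $\mathcal K_D$ has image of finite index in that of $\mathcal K_E$. Therefore the index in $\bar G$ of a decomposition group of $E$ is also unbounded, and Lemma \ref{lem:split} applies to $E$.

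After enlarging $S$, the points $\bar a(y)$ with $y\in\Xi$ have $S$-integral coordinates. Let $A$ be ample on $B$ and let $\epsilon>0$. For $y\in\Xi$ outside a proper closed subset, we obtain
\[
h_P(y)=\sum n_E\,m_S(y,E)+O(1)\leq\epsilon h_A(y)+O(1).
\]
As $P$ is big, there is a constant $C$ with $h_A\leq Ch_P+O(1)$ outside a proper closed subset. Taking $\epsilon<1/C$ shows that $\Xi$ has bounded height outside a proper closed subset. This is impossible, since $\Xi$ is dense and $\dim B\geq1$.
\end{proof}

\section{Twisted cohomology on the multiplicative group}\label{sec:mellin}

In this section $Z$ is a smooth affine variety over $\CC$, and $\Sigma\subset\Gm\times Z$ is a closed subscheme, finite \'etale of degree $e\geq1$ over $Z$. We fix a complex local system $\LL$ on $(\PP^1\times Z)\setminus\Sigma$ with non-trivial monodromy around each component of $\Sigma$. Let $\FF$ be the restriction to $\Gm\times Z$ of its (underived) direct image on $\PP^1\times Z$.

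For $\chi\in\CC^\times\setminus\{1\}$, let $L_\chi$ be the rank one local system on $\Gm$ with monodromy $\chi$. The sheaf $\FF_z\otimes L_\chi$ has non-trivial scalar monodromy at $0$ and $\infty$, and no sections with finite support. So its cohomology equals its compactly supported cohomology, and is concentrated in degree one. The spaces
\[
V_{\chi,z}=\HH^1(\Gm,\FF_z\otimes L_\chi)
\]
form a local system $V_\chi$ on $Z$.

\subsection{Local monodromy}
Fix a smooth curve $C$, a point $o\in C$ with local parameter $t$, and a morphism $C\setminus\{o\}\to Z$. We assume that the points of $\Sigma$ are given near $o$ by Laurent series $p_1(t),\dots,p_e(t)$; this holds after a ramified base change. Let $\gamma_C\in\pi_1(Z,z)$ be the class of a small loop around $o$, joined to a base point $z$ by a path.

\begin{lemma}\label{lem:slopes}
There is a finite set $\Theta_0\subset\CC^\times$ with the following property. Let $\Theta\supset\Theta_0$ be a subgroup of $\CC^\times$, and let $\chi$ have infinite order in $\CC^\times/\Theta$. For $w\in\ZZ$, let $V^w\subset V_{\chi,z}$ be the sum of the generalised eigenspaces of $\gamma_C$ with eigenvalues in $\chi^w\Theta$. Then:
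\begin{enumerate}
\item $V_{\chi,z}=\bigoplus_wV^w$, and $V^w\neq0$ if and only if $w=\ord p_i$ for some $i$;
\item each $V^w$ is stable under $\End(\LL_z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Fix a small $\delta>0$. For $w\in\{\ord p_1,\dots,\ord p_e\}$, put
\[
A_w(t)=\{c:\ \delta\leq|c/t^w|\leq\delta^{-1}\}.
\]
For $t$ in a small punctured disc $\mathbb D^*$, these annuli are disjoint, and $p_i(t)$ lies in the interior of $A_{\ord p_i}(t)$. Their complement in $\Gm$ consists of open annuli on which $\FF$ is locally constant. We put the monodromy eigenvalues of $\FF$ on these open annuli into $\Theta_0$. Then $\FF\otimes L_\chi$ has no compactly supported cohomology on them. Hence, as local systems on $\mathbb D^*$,
\[
V_\chi=\bigoplus_w\HH^1(A_w(t),\FF\otimes L_\chi),
\]
and the $A_w(t)$ have no cohomology in other degrees. Taking Euler characteristics, the summand of index $w$ has dimension
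\[
\sum_{\ord p_i=w}\big(\operatorname{rank}\LL-\dim\FF_{p_i(t)}\big)>0.
\]

In the coordinate $c'=c/t^w$, the annulus $A_w(t)$ becomes a fixed annulus $A$, and $L_\chi$ becomes the exterior product of $L_\chi$ on $A$ with $L_{\chi^w}$ on $\mathbb D^*$. The second factor multiplies all eigenvalues by $\chi^w$. It remains to show that, without this factor, the eigenvalues lie in a finite set independent of $\chi$.

As $t\to0$, the points $p_i(t)/t^w$ in $A$ converge to interior points of $A$. Choose small disjoint closed discs around the limits, and let $A^\circ$ be their complement in $A$. On each disc $L_\chi$ is trivial, so the cohomology of the disc and its monodromy do not depend on $\chi$. After shrinking $\mathbb D^*$, the sheaf $\FF$ is locally constant on $A^\circ\times\mathbb D^*$. So the loop in $\mathbb D^*$ acts on $\HH^*_c(A^\circ,\FF\otimes L_\chi)$ through an automorphism of $\FF|_{A^\circ}$. Its eigenvalues are roots of the minimal polynomial of this automorphism, which does not involve $\chi$. The excision sequence now proves (1).

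(2) The algebras $\End(\LL_z)$ form a local system on $Z$ which is independent of $\chi$, and their action on $V_\chi$ is monodromy equivariant. Add the eigenvalues of $\gamma_C$ on $\End(\LL_z)$ to $\Theta_0$. Then all eigenvalues on $\End(\LL_z)\otimes V^w$ lie in $\chi^w\Theta$, so its image lies in $V^w$.
\end{proof}

\subsection{The Mellin transform}
The next result is the main geometric input of the paper.

\begin{proposition}\label{prop:mellin}
Assume that $\LL$ remains irreducible after base change to any connected finite \'etale cover of $Z$, and that the integers $\ord p_i$ are not all equal. Then one can choose $\Theta$ and $\chi$ in Lemma \ref{lem:slopes} so that
\[
\Gamma=\{g\in\pi_1(Z,z):\ gV^w=V^w\text{ for all }w\}
\]
has infinite index in $\pi_1(Z,z)$.
\end{proposition}

\begin{proof}
Up to a shift, $\FF$ is the intersection complex of $\LL$ on $\Gm\times Z$. Let $\mathcal M$ be the regular holonomic $\mathcal D$-module attached to it by the Riemann--Hilbert correspondence \cite[Ch.~7]{HTT}. Choose a countable algebraically closed field $k\subset\CC$ over which $Z$, $\mathcal M$, $(C,o)$ and $C\setminus\{o\}\to Z$ are defined, and such that $\Theta=\exp(2\pi ik)$ contains $\Theta_0$. Choose $\sigma\in\CC\setminus k$ and put $\chi=\exp(-2\pi i\sigma)$. Then $\chi$ has infinite order modulo $\Theta$.

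Suppose that $\Gamma$ has finite index. The corresponding cover of $Z$ is defined over $k$. As $\gamma_C\in\Gamma$, an \'etale neighbourhood of $o$, punctured at $o$, lifts to this cover over $k$. We may therefore replace $Z$ by the cover and assume that each $V^w$ is a sub-local system of $V_\chi$. By hypothesis, $\mathcal M$ is still simple.

Let $M$ be the module of global sections of the $k$-model of $\mathcal M$. It is a simple module over the ring generated by $\mathcal D(Z_k)$, $c^{\pm1}$ and $s=-c\partial_c$. Set
\[
M(s)=M\otimes_{k[s]}k(s),\qquad
M_\sigma=M(s)\otimes_{k(s)}\CC=M_\CC/(s-\sigma)M_\CC,
\]
where $k(s)$ is embedded in $\CC$ by $s\mapsto\sigma$. The $\mathcal D(Z)$-module $M_\sigma$ is the first relative de Rham cohomology of $\mathcal M\otimes(\OO,d+\sigma\,dc/c)$ along $\Gm\times Z\to Z$. Direct images preserve regularity and commute with the Riemann--Hilbert correspondence. Hence $M_\sigma$ is the regular connection on $Z$ with local system $V_\chi$.

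The pull-back of a regular connection to $\CC((t))$ has exponents $\alpha\in\CC/\ZZ$. They are defined algebraically, and the eigenvalues of $\gamma_C$ are the numbers $\exp(-2\pi i\alpha)$. So $V^w$ corresponds to the largest subconnection $M^w\subset M_\sigma$ whose exponents all lie in $w\sigma+k$.

Let $n\in\ZZ$, and let $\tau\in\Aut(\CC/k)$ satisfy $\tau(\sigma)=\sigma+n$. Such automorphisms exist, since $\sigma$ is transcendental over $k$. We have $c^ns=(s+n)c^n$, so the operator $c^n\otimes\tau$ on $M_\CC$ commutes with $s-\sigma$. It therefore induces a $\tau$-semilinear automorphism of $M_\sigma$ commuting with $\mathcal D(Z_k)$. This automorphism sends subconnections to subconnections and applies $\tau$ to their exponents. Since $\tau(w\sigma+k)=w\sigma+k$, it preserves $M^w$.

Taking $n=0$, we find that $M^w$ is stable under $\Aut(\CC/k(\sigma))$. So it descends to a $k(s)$-subspace of $M(s)$ stable under $\mathcal D(Z_k)$. Taking $n=\pm1$, we find that this subspace is stable under $c^{\pm1}$. Its preimage in $M$ is thus a submodule. If $V^w\neq0$, then clearing denominators shows that this submodule is non-zero. It then equals $M$, and $V^w=V_{\chi,z}$. But at least two of the $V^w$ are non-zero by Lemma \ref{lem:slopes}, which is a contradiction.
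\end{proof}

\section{Singular sets of marked fibrations}\label{sec:sing}

\subsection{Families}\label{ss:fam}
Let $Z$ be a smooth variety over $\Qbar$ and $f\colon Y\to\PP^1\times Z$ a marked fibration over $Z$. We write $Y_z\to\PP^1$ for its member at $z$, and $Y_{z,c}$ for the fibre of this member at $c$. The set $\Delta$ of critical values of $f$ is closed in $\PP^1\times Z$ and contained in $\Gm\times Z$, so it is finite over $Z$. Let $U$ be its complement in $\PP^1\times Z$. By Deligne \cite{Del}, the local system $R^if_*\CC$ on $U$ is a direct sum of irreducible local systems underlying complex sub-variations of Hodge structure. Let $\LL$ be one of them.

After a finite \'etale base change, we may and do assume that
\begin{equation}\label{eq:conn}
\text{the monodromy of $R^if_*\CC$ along $\{0\}\times Z$ has connected Zariski closure.}
\end{equation}
Let $Z^*\subset Z$ be a dense open subset over which $\Delta$ is \'etale. For $z\in Z^*$, the section $c=0$ gives
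\[
\pi_1(U|_{Z^*})=\pi_1(U_z)\rtimes\pi_1(Z^*).
\]
By \eqref{eq:conn}, passing to a finite index subgroup of $\pi_1(Z^*)$ does not change the Zariski closure of the monodromy. So $\LL$ remains irreducible after any \'etale base change $Z_1\to Z$ with $Z_1$ connected. For the same reason, $\pi_1(Z^*)$ fixes each isotypic component of $\LL_z$. Hence $\LL_z$ is isotypic for $z\in Z^*$.

Let $\Sigma$ be the union of the divisorial components of $\Delta$ around which $\LL$ has non-trivial monodromy. Then $\LL$ extends to $(\PP^1\times Z)\setminus\Sigma$. Let $e$ be the degree of $\Sigma$ over $Z$. The functions $c$ and $c^{-1}$ on $\Sigma$ are integral over $\OO_Z$, and $Z$ is normal. So $\Sigma$ is the zero set of a polynomial
\[
c^e+a_1c^{e-1}+\dots+a_e,\qquad a_1,\dots,a_{e-1}\in\OO(Z),\quad a_e\in\OO(Z)^\times .
\]
After a further finite \'etale base change, there is a unit $u\in\OO(Z)^\times$ with $u^e=a_e$. We call $u$ a \emph{scale} of $\LL$. If $e=0$, we take $u=1$.

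\begin{proposition}\label{prop:const}
If $Z$ has a dense integral subset, then there is a finite set $\Sigma^0\subset\Qbar^\times$ such that $\Sigma_z=u(z)\Sigma^0$ for all $z\in Z$.
\end{proposition}

\begin{proof}
We may assume that $e\geq1$. Replacing $c$ by $c/u$, we may also assume that $a_e=1$. We must show that $a=(a_1,\dots,a_e)$ is constant. Suppose not, and take $Z^\circ\subset Z^*$, $F$, $D$, $z$, $\gamma$ and $\Pi$ as in Proposition \ref{prop:index}.

Take a curve transverse to $D$ at a general point, and let $C$ be a ramified cover of it on which the points of $\Sigma$ become Laurent series $p_1,\dots,p_e$. We may take $\gamma_C$ to be a power of $\gamma$. As $a_e=1$, the sum of the $\ord p_i$ is zero. As $a$ has a pole along $D$, they are not all zero. So they are not all equal, and Proposition \ref{prop:mellin} applies over $Z^\circ$. It gives $\chi$ and a decomposition $V_{\chi,z}=\bigoplus V^w$ whose stabiliser $\Gamma$ has infinite index in $\pi_1(Z^\circ)$.

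We claim that $\Pi\subset\Gamma$. The centraliser of $\gamma$ preserves the generalised eigenspaces of $\gamma_C$, so it lies in $\Gamma$. Over $F$ the set $\Sigma$ is constant, so $\LL$ restricts to a local system on $(\PP^1\setminus\Sigma_z)\times F$. Therefore $\pi_1(F)$ acts on $V_{\chi,z}$ through automorphisms of $\LL_z$. These preserve each $V^w$ by Lemma \ref{lem:slopes}(2), which proves the claim.

Next we show that $V_\chi$ extends to a local system on $Z$. Put $Y^\circ=Y\setminus(Y_0\cup Y_\infty)$ and let $g\colon Y^\circ\to Z$ be the projection. The divisors $Y_0$ and $Y_\infty$ are disjoint and smooth over $Z$. By Ehresmann's theorem, $R^{i+1}g_!(f^*L_\chi)$ is therefore locally constant on $Z$. The decomposition theorem \cite{BBD} for the proper map $Y^\circ\to\Gm\times Z$ shows that $V_\chi$ is a direct summand of its restriction to $Z^\circ$. So the monodromy of $V_\chi$ factors through $\pi_1(Z)$.

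The tuple of projectors onto the $V^w$ is thus fixed by $\Pi$ and has infinite orbit under $\pi_1(Z)$. These projectors and the representation of $\pi_1(Z)$ are defined over a finitely generated subring of $\CC$. Any finite number of elements of the orbit remain distinct modulo a suitable maximal ideal of this ring, and the residue field is finite. We obtain finite quotients of $\pi_1(Z)$ in which $\Pi$ has arbitrarily large index. This contradicts Proposition \ref{prop:index}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sing}}
Marked fibrations of type $(N,h)$ are parametrised by a scheme $\mathcal H$ of finite type over $\ZZ$, open in a Hilbert scheme. By noetherian induction, it suffices to consider a closed subvariety of $\mathcal H_{\Qbar}$ in which the $\OO_{K,S}$-points are dense, and to prove the assertion on a dense open subset of it.

Resolve its singularities and make the finite \'etale base changes of \S\ref{ss:fam}. This gives a smooth variety $Z$ with a dense integral subset. For $z\in Z^*$, an irreducible summand of $R^if_{z*}\CC$ is isomorphic to a summand of one of finitely many isotypic local systems $\LL_z$. Its singular set is then $\Sigma_z$, and we conclude by Proposition \ref{prop:const}. \qed

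\section{Calabi--Yau fibres}\label{sec:CY}

\subsection{Period maps}
We keep the notation of \S\ref{ss:fam} and assume that $Z$ has a dense integral subset.

\begin{lemma}\label{lem:period}
Suppose that $\LL$ has scalar monodromy along $\{0\}\times Z$, and use parallel transport to identify the flag varieties of its stalks near $\{0\}\times Z$. Then the Hodge filtration of $\LL$ at $(c,z)$ depends only on $c/u(z)$, for $c/u(z)$ small.

If the monodromy along $\{0\}\times Z$ is trivial, then moreover $\LL$ is the pull-back of a local system on $\PP^1\setminus\Sigma^0$ under $(c,z)\mapsto c/u(z)$.
\end{lemma}

\begin{proof}
We may assume that $u=1$. By Proposition \ref{prop:const}, $\LL$ is a local system on $(\PP^1\setminus\Sigma^0)\times Z$. Its monodromy along every $\{c\}\times Z$ is therefore given by the same character, which proves the second assertion.

For small $c$, the set $U\cap(\{c\}\times Z)$ is a dense open subset of $Z$, on which the local system $\End(\LL)$ is trivial. By the theorem of the fixed part \cite[\S7]{Sch}, a flat section which has type $(0,0)$ at one point has type $(0,0)$ everywhere. Apply this to the projectors of the Hodge decomposition at one point. It follows that the Hodge decomposition of $\LL$ is flat along $\{c\}\times Z$.
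\end{proof}

The next lemma allows us to fix the fibre at $0$ in a family. Let $X$ be either a canonically polarised variety, or a polarised variety with trivial canonical bundle. In the first case, let $\mathcal H'\subset\mathcal H_{\Qbar}$ be the open subscheme on which $\omega_{Y/\PP^1}$ is $f$-ample. In the second case, let $\mathcal H'$ be the open and closed subscheme on which $Y_0$ is connected with trivial canonical bundle. Let $\mathcal H_X\to\mathcal H'$ be the scheme of polarised isomorphisms $Y_0\cong X$.

\begin{lemma}\label{lem:fix}
The fibrations in Theorem \ref{thm:can}, respectively Theorem \ref{thm:CY}(1), lift to an integral subset of $\mathcal H_X$.
\end{lemma}

\begin{proof}
They form an integral subset of $\mathcal H'$. As the fibres $Y_0$ are not uniruled, the morphism $\mathcal H_X\to\mathcal H'$ is finite and unramified by \cite{MM}. Its non-empty fibres are torsors under the polarised automorphism group of $X$. It is therefore \'etale over its reduced image, which is closed. Now apply Chevalley--Weil.
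\end{proof}

\subsection{Proof of Theorem \ref{thm:CY}}
Let $m$ be the dimension of the fibres. Take a component of the closure of the set of fibrations in question, working in $\mathcal H_X$ in case (1) and in $\mathcal H'$ in case (2). A resolution and finite \'etale base changes give a variety $Z$ as in \S\ref{ss:fam}, with $i=m$ and with a dense integral subset. It suffices to show that all $Y_z$, for $z\in Z(\Qbar)$, have the same geometric generic fibre up to scaling.

Since $h^{m,0}=1$, the line $\HH^{m,0}$ lies in one of the summands $\LL$. Rescale $c$ so that this summand has scale $1$. We claim that it has scalar monodromy along $\{0\}\times Z$. In case (1) this is clear, as $Y_0=X\times Z$.

In case (2), $\LL$ is an irreducible local system on $(\PP^1\setminus\Sigma^0)\times Z$, so it is an exterior product $\mathcal P\boxtimes\mathcal A$. Choose $z\in Z^*$ such that $Y_z$ has a fibre whose only singularity is an ordinary double point. Let $\nu$ be the vanishing cycle and $T$ the local monodromy. This fibre is normal and connected, hence integral. So $\omega_{Y_z/\PP^1}$ is trivial near it; let $\omega$ be a generator. In local coordinates the fibration is $t=\sum x_j^2$, and $\omega$ is a unit times $dx_0\wedge\dots\wedge dx_m/dt$. Hence
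\[
\int_\nu\omega=t^{(m-1)/2}(b+O(t)),\qquad b\neq0.
\]
By the Picard--Lefschetz formula, $T-1$ has rank exactly one on $\LL_z$. As $\LL_z$ is a sum of $\operatorname{rank}\mathcal A$ copies of $\mathcal P$, the rank of $\mathcal A$ is one. This proves the claim.

By Lemma \ref{lem:period}, the line $\HH^{m,0}(Y_{z,c})$ depends only on $c$ for $c$ small. Fix $z_0$. Near $(0,z_0)$, the family $Y_{z,c}$ is induced by a map to the Kuranishi space of $Y_{z_0,0}$. Contraction with a volume form identifies $\HH^1(T)$ with $\HH^{m-1,1}$, so the line $\HH^{m,0}$ defines an injective map on this space. Hence the map to the Kuranishi space depends only on $c$.

As $Z(\CC)$ is connected, it follows that any $z,z'\in Z(\Qbar)$ satisfy $Y_{z,c}\cong Y_{z',c}$ for all sufficiently small $c\in\CC$. Taking $c$ transcendental, we see that the generic fibres of $Y_z$ and $Y_{z'}$ become isomorphic over an extension of $\Qbar(c)$, and hence over its algebraic closure. \qed

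\subsection{Proof of Corollary \ref{cor:K3}}
The polarised variety $(Y_0,\OO(1))$ has bounded degree and good reduction outside $S$. Over $\Qbar$ there are finitely many possibilities for it. For K3 surfaces this is a theorem of Andr\'e \cite[Thm.~1.3.1]{And}. In the abelian case it follows from \cite{Fal}, applied to the polarised Albanese variety of $Y_0$. Now apply Theorem \ref{thm:CY}(1). \qed

\section{Canonically polarised fibres}\label{sec:can}

Let $X$ be as in Theorem \ref{thm:can}, and put $m=\dim X$. Now no single summand of $R^mf_*\CC$ need determine the fibres, and different summands could have independent scales. We show that the scales embed the parameter space in a torus, and then rule out any variation by passing to cyclic covers.

\subsection{The torus of scales}
Consider pairs $(f\colon Y\to\PP^1,\iota)$ over $\Qbar$, where $Y$ is smooth and projective, $f$ is smooth over $0$ and $\infty$, the bundle $\omega_{Y/\PP^1}$ is $f$-ample, and $\iota\colon Y_0\cong X$. They form an algebraic stack $\mathfrak M$, locally of finite type. It is separated, by the uniqueness of relative canonical models. The automorphism scheme of $f$ is unramified over a neighbourhood of $0$, so these pairs have no non-trivial automorphisms. Thus $\mathfrak M$ is an algebraic space. We replace it by a finite type open subspace containing the image of $\mathcal H_X$.

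By Lemma \ref{lem:fix}, the fibrations in Theorem \ref{thm:can} give an integral subset of $\mathfrak M$. Let $W$ be the normalisation of a component of its closure, and let $\widetilde W\to W$ be a proper birational morphism from a smooth variety. Over $\widetilde W$, the monodromy of $R^mf_*\CC$ along $c=0$ is trivial. Write
\[
R^mf_*\CC=\bigoplus_j\LL_j
\]
as in \S\ref{ss:fam}, and let $J$ be the set of indices for which $\LL_j$ has a non-empty singular set. For $j\in J$, the constant term of the polynomial defining this set is a unit on $\widetilde W$, hence on $W$.

Put $T=\Gm^J$. Let $Z\subset W\times T$ be a connected component of the finite \'etale cover of $W$ obtained by adjoining scales $u_j$ for all $j\in J$. It has a dense integral subset and comes with a morphism
\[
u=(u_j)_{j\in J}\colon Z\to T.
\]
Proposition \ref{prop:const} and Lemma \ref{lem:period} apply to each $\LL_j$ over $Z\times_W\widetilde W$. In particular, there are non-empty finite sets $\Sigma_j^0$ such that
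\begin{equation}\label{eq:crit}
u_j(z)\Sigma_j^0\subset\Delta_z\qquad(j\in J,\ z\in Z),
\end{equation}
where $\Delta_z$ is the set of critical values of $Y_z$.

\begin{lemma}\label{lem:torelli}
Let $z,z'\in Z(\CC)$ and $\lambda\in\CC^\times$ satisfy $u_j(z')=\lambda u_j(z)$ for all $j\in J$. Then there is an isomorphism $Y_z\cong Y_{z'}$ which covers $c\mapsto\lambda c$ and is the identity on $X$.
\end{lemma}

\begin{proof}
Rescale the coordinate of $Y_{z'}$ by $\lambda$, and let $U'\ni0$ be the set of common regular values of the two fibrations. By Lemma \ref{lem:period}, they define the same representation of $\pi_1(U',0)$ on $\HH^m(X,\CC)$, and they have the same period map near $0$. By the Torelli property, the period map is injective on the Kuranishi space of $X$. So the two fibrations are isomorphic over a small disc, by an isomorphism which is the identity on $X$.

The scheme of isomorphisms between their fibres is finite and unramified over $U'$. Let $I$ be the component containing the section just constructed over the disc. It is finite \'etale over $U'$. The tautological isomorphism over $I$ induces a flat isomorphism on $\HH^m$. The identity of $\HH^m(X,\CC)$ also extends to a flat isomorphism over $U'$. The two agree at one point of $I$, hence everywhere.

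Thus each point of $I$ over $0$ is an automorphism of $X$ acting trivially on $\HH^m(X,\CC)$, and so is the identity. Therefore $I=U'$, and the two fibrations are isomorphic over $U'$. Each is its own relative canonical model, so they are isomorphic over $\PP^1$.
\end{proof}

\begin{lemma}\label{lem:open}
The closure $T_0$ of $u(Z)$ is a translate of a subtorus. The morphism $u\colon Z\to T_0$ is an open immersion whose complement has codimension at least two.
\end{lemma}

\begin{proof}
The first assertion is Theorem \ref{thm:laurent}. By Lemma \ref{lem:torelli}, two points with the same image under $u$ have the same image in $\mathfrak M$. Now $Z\subset W\times T$, and $W\to\mathfrak M$ is finite and generically injective. So $u$ is quasi-finite and birational onto $T_0$. By Zariski's main theorem it is an open immersion.

Suppose that the complement contains a divisor, with equation $\varphi=0$. Then $\varphi$ is a unit on $Z$. Theorem \ref{thm:laurent}, applied to $(u,\varphi)\colon Z\to T\times\Gm$, shows that the graph of $\varphi$ is dense in a translate of a subtorus. So $\varphi$ is a constant times a character, and has no zeros. This is a contradiction.
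\end{proof}

\subsection{Proof of Theorem \ref{thm:can}}
By Lemma \ref{lem:torelli}, it suffices to show that $T_0$ is contained in a single orbit of the diagonal action of $\Gm$ on $T$. Suppose not. Then $T_0$ is stable under a one-dimensional subtorus other than the diagonal. By Lemma \ref{lem:open}, a general orbit of this subtorus lies in $Z$. We obtain a family of fibrations $Y_t\to\PP^1$, parametrised by $t\in\Gm$, such that
\begin{equation}\label{eq:fin}
t\mapsto u(t)\ \text{ is finite-to-one modulo the diagonal.}
\end{equation}
Non-isotriviality is an open condition, so we may assume that $Y_t\to\PP^1$ is not isotrivial for general $t$.

Let $\pi\colon Y'_t\to Y_t$ be the cyclic cover given by $x^n=c$. It is branched along the two marked fibres, so the $Y'_t$ form a smooth projective family over $\Gm$. If $\Phi$ denotes the class of a fibre, then
\[
K_{Y'_t}\sim_{\mathbb Q}\pi^*\Big(K_{Y_t/\PP^1}-\frac2n\Phi\Big).
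\]
The relative canonical divisor of a non-isotrivial fibration over a curve with canonically polarised general fibre is big \cite{Kol}. So for $n$ large, the general $Y'_t$ is of general type. Viehweg and Zuo \cite[Thm.~0.1]{VZ} proved that a smooth projective family over $\Gm$ whose general fibre is of general type is birationally isotrivial. Hence infinitely many $Y'_t$ have the same canonical model $Y^{\mathrm{can}}$.

The group $\Aut(Y^{\mathrm{can}})$ is finite. So for infinitely many $t$, the covering groups give the same action of $\mu_n$ on $Y^{\mathrm{can}}$. For each such $t$, the coordinate $x$ gives a rational function $x_t$ on $Y^{\mathrm{can}}$. The inverse of $Y'_t\dashrightarrow Y^{\mathrm{can}}$ contracts no divisor. Therefore the divisor of $x_t$ is a sum, with coefficients $\pm1$, of distinct prime divisors fixed pointwise by $\mu_n$. There are only finitely many such sums, so infinitely many of the $x_t$ are proportional.

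Passing to $\mu_n$-invariants, we find infinitely many $t$ for which the $Y_t$ are birational over $\PP^1$ up to scaling. They are relative canonical models, so they are isomorphic up to scaling. For these $t$, we have $\Delta_t=\lambda_t\Delta^0$ for a fixed finite set $\Delta^0$ and some $\lambda_t\in\CC^\times$. By \eqref{eq:crit}, the points $\lambda_t^{-1}u(t)$ then lie in a finite set. This contradicts \eqref{eq:fin}. \qed

\subsection{Proof of Corollary \ref{cor:surf}}
Replacing $c$ by $c^{-1}$ if necessary, we may assume that $g=2$ or that $Y_{0,\Qbar}$ is not hyperelliptic. The genus is bounded in terms of $(N,h)$, so by \cite{Fal} there are finitely many possibilities for $Y_{0,\Qbar}$. For each of them, the map $\operatorname{Sym}^2\HH^0(\omega)\to\HH^0(\omega^{\otimes2})$ is surjective. This is Max Noether's theorem when $g\geq3$, and is immediate when $g=2$. Moreover, the automorphism group of a curve of genus at least two acts faithfully on $\HH^1$. So these curves have the Torelli property, and Theorem \ref{thm:can} applies. \qed

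\end{document}
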